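# Asymptotic Cones and Quasi-isometric Higman Embeddings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented group with polynomial Dehn function and continuum many asymptotic cones, no two of which are homotopy equivalent. No set-theoretic hypothesis is used, and under the Continuum Hypothesis no finitely generated group has more. The proof prescribes the metric on a cyclic subgroup by a quasi-isometric Higman embedding, and then amalgamates along that subgroup so that its cone can be recovered from the topology of the ambient cone. The same method yields finitely presented groups with divergence $n^\alpha$ for every computable $\alpha\in(1,2)$.

## 1. Introduction

A quasi-isometric Higman embedding places a recursively presented group inside a finitely presented one without distorting its metric. Wagner [W] has recently given a scheme for building such embeddings in which the Dehn function of the larger group is bounded in terms of the time needed to solve the Word Problem in the smaller one.

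In this paper we apply such embeddings to the question of how many asymptotic cones a finitely presented group can have. Our main result is the following.

**Theorem 1.1.** *There is a finitely presented group $G$ with Dehn function $\delta_G(n)\preceq n^{10}$ which has $2^{\aleph_0}$ asymptotic cones, no two of which are homotopy equivalent. These cones can be obtained by fixing any non-principal ultrafilter and varying the scaling sequence, or by fixing the scaling sequence $(n)$ and varying the ultrafilter.*

To our knowledge, the best earlier result in ZFC is that of Osin and Ould Houcine [OO], who found a finitely presented group with countably infinitely many pairwise non-homeomorphic cones. Together with the work of Kramer, Shelah, Tent and Thomas [KSTT], Theorem 1.1 determines the maximum.

**Corollary 1.2.** *For the scaling sequence $(n)$, the largest number of homeomorphism types of asymptotic cones of a finitely presented group is $2^{\aleph_0}$ if the Continuum Hypothesis holds, and $2^{2^{\aleph_0}}$ if it fails. In both cases this is also the largest number for a finitely generated group.*

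Theorem 1.1 rests on a more technical statement. Call a metric space *$k$-thin* if each of its compact subsets has covering dimension at most $k$. A *scale* is a choice of ultrafilter and scaling sequence, and $\mathrm{Con}_{\mathfrak s}$ denotes the asymptotic cone at the scale $\mathfrak s$.

**Theorem 1.3.** *Let $C$ be a finitely generated subgroup of a finitely presented group $H$, equipped with the restriction $d_H$ of a word metric of $H$. Fix $k\ge0$ and set*
$$G_0=(H\times\mathbb Z^{2k+3})*_C(C\times\mathbb Z^{k+2}),\qquad G=G_0*G_0.$$
*Then $G$ is finitely presented. Suppose $\mathfrak s$ and $\mathfrak s'$ are scales at which the cone of $(C,d_H)$ is connected and $k$-thin. If $\mathrm{Con}_{\mathfrak s}(G)$ and $\mathrm{Con}_{\mathfrak s'}(G)$ are homeomorphic, then so are $\mathrm{Con}_{\mathfrak s}(C,d_H)$ and $\mathrm{Con}_{\mathfrak s'}(C,d_H)$.*

Nothing is assumed about the cones of $H$, so $H$ may be the output of any embedding theorem. For example, by [O] and Theorem 1.3, every finitely generated recursively presented group with $k$-thin cones embeds in a finitely presented group with at least as many homeomorphism types of cones.

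Our second application concerns divergence. Gauges are defined in Section 1.2.

**Theorem 1.4.** *Let $\ell$ be an effective gauge which is non-decreasing on $\mathbb N$. Then there is a finitely presented group whose divergence is equivalent to $n\,\ell(n)$. In particular, $n\log n$ and $n^\alpha$, for every computable $\alpha\in(1,2]$, are divergence functions of finitely presented groups.*

### 1.1. Background

Gromov [Gr] asked whether the asymptotic cone of a finitely generated, or finitely presented, group can depend on the ultrafilter. Thomas and Velickovic [TV] found a finitely generated group with two non-homeomorphic cones. Druţu and Sapir [DS] found one with continuum many, distinguished by their fundamental groups. Both groups are infinitely presented, and they record different information in relators of widely separated lengths.

For finitely presented groups, the first answer depended on set theory. By [KSTT], a uniform lattice in $\mathrm{SL}_3(\mathbb R)$ has $2^{2^{\aleph_0}}$ cones up to homeomorphism if the Continuum Hypothesis fails. If it holds, such a lattice has just one, and every finitely generated group has at most $2^{\aleph_0}$. Ol'shanskii and Sapir [OS] then used $S$-machines to obtain two cones in ZFC, and Osin and Ould Houcine [OO] obtained infinitely many. This left open the question:

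> Is there, in ZFC, a finitely presented group with uncountably many pairwise non-homeomorphic asymptotic cones?

Theorem 1.1 answers it. We do not prove that our cones have non-isomorphic fundamental groups.

Divergence was studied by Gersten [Ge], and polynomial divergence of every integer degree occurs [Ma]. Brady and Tran [BT] realized a dense set of exponents in $[2,\infty)$ by finitely presented groups. Infinitely presented groups can have non-linear divergence that is nearly linear at a sparse set of scales [OOS]. We know of no earlier finitely presented group whose divergence lies strictly between linear and quadratic.

### 1.2. Gauges

A *gauge* is a function $\ell:\mathbb Z\to[0,\infty)$ such that
$$\ell(0)=0,\qquad \ell(-x)=\ell(x),\qquad \ell(x+y)\le\ell(x)+\ell(y),\qquad \ell(x)\ge c\log(1+|x|)$$
for some constant $c>0$. A gauge is:

- *effective* if there are a computable function $\lambda:\mathbb N_{>0}\to\mathbb N$ and a constant $K$ with $\ell(x)\le\lambda(x)\le K\ell(x)$;
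- *efficient* if, in addition, $\ell(x)\ge\sqrt{|x|}$ and $\lambda(x)$ can be computed, in binary, in time polynomial in $\log x$.

Ol'shanskii [O] showed that computable length functions of this kind are realized, up to constants, inside finitely presented groups. We give a version of his construction whose Word Problem is fast enough for Wagner's theorem to bound the Dehn function.

We then design one gauge for which the cones of $\mathbb Z$ include $\mathbb R\times\Sigma$ for continuum many solenoids $\Sigma$. The use of widely separated scales for this purpose follows [TV] and [DS].

### 1.3. Walls and chambers

An embedding alone does not suffice, because the cones of the overgroup are unknown and might all contain every solenoid. We therefore make the subgroup an edge group of a splitting. Its cosets converge to *walls*, which are thin and separate the cone. The cosets of the vertex groups converge to *chambers*, which no thin set can separate because of their Euclidean factors. Homeomorphisms therefore preserve chambers, and we recover the walls from their intersections.

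Recognizing parts of a cone by their separation properties goes back to Kapovich and Leeb [KL], and is also used in [DS] and [OO]. The free product in Theorem 1.3 serves to turn homotopy equivalences into homeomorphisms. The idea that small essential loops pin down points comes from the study of wild spaces, as in [CE].

### 1.4. Outline of contents

Section 2 collects preliminaries. Section 3 realizes gauges in finitely presented groups, and Section 4 constructs the solenoidal gauge. Section 5 studies the group $G$ and its cones. The theorems are proved in Sections 6–8.

## 2. Preliminaries

We write $f\asymp g$ if each function is at most a constant multiple of the other. We write $f\preceq g$ if $f(n)\le Kg(Kn)+Kn+K$ for some $K$. Two functions are *equivalent* if $f\preceq g\preceq f$.

### 2.1. Asymptotic cones

A scale is a pair $\mathfrak s=(\omega,(r_n))$, where $\omega$ is a non-principal ultrafilter on $\mathbb N$ and $r_n\to\infty$. Let $X$ be a metric space with base point $o$. The cone $\mathrm{Con}_{\mathfrak s}(X)$ consists of the sequences $(x_n)$ with $d(o,x_n)=O(r_n)$, with distance $\lim_\omega d(x_n,y_n)/r_n$, where sequences at distance zero are identified.

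For subsets $Z_n\subseteq X$, let $\lim Z_n$ be the set of points having a representative with $x_n\in Z_n$ for almost all $n$. Here and below, "almost all" refers to $\omega$. This set is closed, and
$$d(x,\lim Z_n)=\lim_\omega d(x_n,Z_n)/r_n .$$
Bi-Lipschitz spaces have bi-Lipschitz cones. The cones of a finitely generated group are geodesic, and left multiplication by a representative of any point is an isometry.

### 2.2. Two topological lemmas

**Lemma 2.1.** *Let $X$ be a connected metric space, let $m\ge k+2$, and let $F\subseteq X\times\mathbb R^m$ be closed and $k$-thin. Then the complement of $F$ is connected.*

*Proof.* The intersection of $F$ with a fiber $\{x\}\times\mathbb R^m$ is a countable union of compact sets of dimension at most $k$. It therefore has dimension at most $k\le m-2$, and its complement in the fiber is non-empty and connected [HW, Theorems III 2 and IV 4].

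Suppose the complement of $F$ is a disjoint union of open sets $U$ and $V$. Each fiber meets exactly one of them. Their projections to $X$ are thus disjoint open sets covering $X$, so one of them is empty. ∎

**Lemma 2.2.** *Let a closed disc $\Delta$ be the union of closed sets $\Delta^+$ and $\Delta^-$. Suppose $p,q$ divide $\partial\Delta$ into two arcs, one contained in $\Delta^+$ and the other in $\Delta^-$. Then $p$ and $q$ lie in the same component of $\Delta^+\cap\Delta^-$.*

*Proof.* If not, the compact set $\Delta^+\cap\Delta^-$ is a disjoint union of closed sets $E_0\ni p$ and $E_1\ni q$. Choose a continuous $\varphi:\Delta\to[0,1]$ equal to $0$ on $E_0$ and to $1$ on $E_1$. The map to the circle given by $e^{\pm i\pi\varphi}$ on $\Delta^\pm$ is continuous and has degree $\pm1$ on $\partial\Delta$, which is impossible. ∎

### 2.3. The embedding theorem

**Theorem 2.3** ([W, Theorem 1.1]). *Let $D$ be a finitely generated group. Suppose the words representing the identity are accepted by a multi-tape non-deterministic Turing machine with time function $\preceq f$, where $f$ is superadditive. Then for each $\varepsilon>0$, the group $D$ embeds quasi-isometrically in a finitely presented group $H$ with $\delta_H(n)\preceq n^4+f(n)^{2+\varepsilon}$.*

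Only the value $10$ of the exponent in Theorem 1.1 requires this bound. The earlier theorem of Birget, Ol'shanskii, Rips and Sapir [BORS] gives the same conclusions with a larger exponent.

## 3. Cyclic subgroups with prescribed length

Throughout this section, $\ell$ is an effective gauge and $\lambda$ is as in Section 1.2.

### 3.1. The group $D$

Let $\Phi$ be the free product of seven infinite cyclic groups, generated by $a_0,a_1,b,c_1,c_2,c_3,z$. The six generators other than $z$, and their inverses, are called *code letters*.

For $x\ge1$, let $\nu=\nu(x)$ be the least integer with $2^\nu>\max(x,100+10\lambda(x))$, and set
$$m=m(x)=100+\lceil10\lambda(x)/(4\nu+3)\rceil .$$
Then $m<2^\nu$. For $0\le j<2^\nu$, let $[j]$ be the $\nu$-digit binary expansion of $j$, with each digit $i$ written as $a_ib$. Define
$$U_{x,j}=c_1[x]c_2[j]c_3,\qquad W_x=U_{x,1}\cdots U_{x,m},\qquad R_x=W_xz^{-x}.$$

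Each *block* $U_{x,j}$ has length $4\nu+3$, and each letter of $W_x$ is a syllable. Since $\lambda(x)\le K\ell(1)x$, we have $\nu=O(\log(1+x))=O(\ell(x))$. Hence
$$|W_x|\ge\max(700,\,10\ell(x))\qquad\text{and}\qquad |W_x|=O(\ell(x)).\tag{3.1}$$
Let $D$ be the quotient of $\Phi$ by the normal closure of the words $R_x$, $x\geq 1$.

**Lemma 3.1.** *The symmetrized set generated by the $R_x$ satisfies the condition $C'(1/30)$ over the free product $\Phi$.*

*Proof.* A block or inverse block occurs exactly once among all the cyclic words $R_x^{\pm1}$. So if two elements of the symmetrized set have a common prefix containing such a word in its interior, they are equal.

Consequently, a piece of $R_x^{\pm1}$ with its two end syllables removed contains no whole block or inverse block. The piece thus has at most $2(4\nu+2)+3<3(4\nu+3)$ syllables, whereas $R_x$ has more than $100(4\nu+3)$. ∎

We use Greendlinger's lemma for free products [LS, Theorem V.9.3]. Under $C'(\mu)$ with $\mu\le1/6$, the normal form of a non-trivial element of the normal closure contains more than the proportion $1-3\mu$ of the syllables of a cyclic permutation of a relator or its inverse, as a subword. Discarding the two end syllables of this subword and using (3.1), we obtain the following.

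> $(*)$ If $w\in\Phi\setminus\{1\}$ is trivial in $D$, then its normal form contains a string $s$ of consecutive syllables, not including the last one, such that $st$ is a cyclic permutation of some $R_x^{\pm1}$ and $s$ has at least $\frac45|W_x|$ code letters.

Replacing such a string $s$ by $t^{-1}$ and passing to normal form is called a *move*. A move preserves the image in $D$ and decreases the number of code letters.

**Lemma 3.2.** *We have $|z^x|_D\asymp\ell(x)$.*

*Proof.* The upper bound follows from the relation $z^x=W_x$ and (3.1).

For $u\in\Phi$ in normal form, let $\mathrm{wt}(u)$ be the number of code letters plus the sum of $\ell(j)$ over the syllables $z^j$. This weight is subadditive. In a move associated to $R_y$,
$$\mathrm{wt}(s)\ge\tfrac45|W_y|,\qquad \mathrm{wt}(t)\le\tfrac15|W_y|+\ell(y)\le\tfrac3{10}|W_y|.$$
So moves decrease the weight.

Suppose $u$ represents $z^x$ in $D$, but $u\ne z^x$ in $\Phi$. Apply $(*)$ to $uz^{-x}$. All its syllables except the last are syllables of $u$, so a move can be applied to $u$. After finitely many moves we arrive at $z^x$. Hence $\mathrm{wt}(u)\ge\ell(x)$. Finally, a word of length $n$ has weight at most $n\max(1,\ell(1))$. ∎

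### 3.2. The finitely presented overgroup

**Lemma 3.3.** *The words representing the identity in $D$ are accepted by a non-deterministic Turing machine. If $\ell$ is efficient, the machine can be chosen with time function $\preceq n^{2.2}$.*

*Proof.* The machine stores a normal form, with exponents in binary, and guesses moves until it reaches the empty word. By $(*)$, it accepts exactly the words that are trivial in $D$.

On an input of length $n$ there are at most $n$ moves, each with $|W_x|\le\frac54n$. If $\ell$ is efficient, then $x\le\ell(x)^2\le n^2$ in each move. All exponents therefore remain $O(n^3)$, and the stored word has length $O(n\log n)$.

To perform a move, the machine guesses $x$, writes out $R_x$, guesses a cyclic permutation and a position, makes the substitution, and reduces the result using a stack. This takes time $n(\log n)^{O(1)}$. The total time is $n^2(\log n)^{O(1)}$. ∎

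**Lemma 3.4.** *There are a finitely presented group $H$ and an element $z\in H$ with $|z^x|_H\asymp\ell(x)$. If $\ell$ is efficient, then $H$ can be chosen with $\delta_H(n)\preceq n^{4.5}$.*

*Proof.* Every time function is bounded by a superadditive function, so Theorem 2.3 applies to $D$. An injective homomorphism that is a quasi-isometric embedding is bi-Lipschitz, so Lemma 3.2 gives the estimate for $z$. In the efficient case take $f(n)=n^{2.2}$ and $\varepsilon=0.04$. ∎

## 4. The solenoidal gauge

### 4.1. Solenoids

Let $p_1<p_2<\cdots$ be the primes. For a set $S$ of positive integers and $j\ge0$, put
$$M_j(S)=\prod_{i\in S,\ i\le j}p_i^{\,j}.$$
Then $M_0=1$ and $M_{j-1}$ divides $M_j$. Also $M_j\le2^{j^3}$, since $p_j\le 2^j$. Define
$$\Sigma_S=\{(\theta_j)_{j\ge0}:\ \theta_j\in\mathbb R/\mathbb Z,\ \ (M_j/M_{j-1})\theta_j=\theta_{j-1}\text{ for } j\geq 1\}.$$
Write $\|\cdot\|$ for the distance to the nearest integer. We metrize $\Sigma_S$ by the norm $\|\theta\|=\sum_j2^{-j}\|\theta_j\|$. Let $\kappa:\mathbb R\to\Sigma_S$ be the homomorphism $\kappa(t)=(t/M_j)_j$. The cosets of $\kappa(\mathbb R)$ are called *leaves*.

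**Lemma 4.1.** *The space $\mathbb R\times\Sigma_S$ is connected and $2$-thin. Distinct sets $S$ give non-homeomorphic spaces.*

*Proof.* As an inverse limit of circles, $\Sigma_S$ is compact, connected, and of dimension at most one. By homotopy invariance and continuity of Čech cohomology,
$$\check H^1(\mathbb R\times\Sigma_S;\mathbb Z)\cong\bigcup_jM_j^{-1}\mathbb Z=\mathbb Z[1/p_i:i\in S].$$
This group is $p_i$-divisible exactly when $i\in S$. ∎

The second part of the next lemma is a form of a result of Fort [F].

**Lemma 4.2.** *Suppose $S\ne\emptyset$.*

1. *There are points of $\Sigma_S\setminus\kappa(\mathbb R)$ arbitrarily close to $0$.*
2. *If $E$ is a compact connected subset of the plane, then every continuous map $f:E\to\Sigma_S$ has image in a single leaf.*

*Proof.* (1) Since $M_i\to\infty$, the subgroup defined by $\theta_0=\dots=\theta_j=0$ is uncountable. Its diameter is at most $2^{-j}$, and it meets $\kappa(\mathbb R)$ in the countable set $\kappa(M_j\mathbb Z)$.

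(2) Translate so that $f(e)=0$ for some $e\in E$, and let $f_j$ be the coordinates of $f$. The homotopy class of $f_j$ lies in $\check H^1(E;\mathbb Z)$, which is free abelian by Alexander duality. This class is divisible by $M_i/M_j$ for every $i>j$, so it vanishes.

Thus $f_j$ lifts to a continuous map $F_j:E\to\mathbb R$ with $F_j(e)=0$. The function $M_jF_j-F_0$ is integer-valued, so it is zero by connectedness. Hence $f=\kappa\circ F_0$. ∎

### 4.2. The gauge

Write each $n\ge1$ in binary as $1\varepsilon_1\cdots\varepsilon_{J(n)}$, and let $S_n=\{i:\varepsilon_i=1\}$. Put $d_n=2^{4^n}$ and $N_n=d_n^{3/2}$. Define
$$\ell_n(x)=d_n\sum_{j=0}^{J(n)}2^{-j}\left\|\frac{x}{N_nM_j(S_n)}\right\|,\qquad \ell_*(x)=\sqrt{|x|}+\sum_{n\ge1}\ell_n(x).$$
Directly from the definition,
$$\ell_n(x)\le d_n\qquad\text{and}\qquad\ell_n(x)\le2|x|\,d_n^{-1/2}.\tag{4.1}$$

**Lemma 4.3.** *The function $\ell_*$ is an efficient gauge.*

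*Proof.* The series converges by (4.1). Every summand is symmetric and subadditive, and $\ell_*(x)\ge\sqrt{|x|}$.

Let $x\ge1$. By (4.1), the terms with $d_n>x^2$ have sum at most $4$. There are $O(\log\log(x+2))$ other terms, each given by an explicit formula in integers with $O(\log(x+2))$ digits. So $\ell_*(x)$ can be computed with bounded additive error in time polynomial in $\log x$. As $\ell_*(x)\ge1$, this provides $\lambda$. ∎

Given $S$ and $J\geq 0$, let $n(S,J)$ be the integer with binary expansion $1\varepsilon_1\cdots\varepsilon_J$, where $\varepsilon_i=1$ exactly when $i\in S$. Fix a non-principal ultrafilter $\omega$, and let $\mathfrak s(S)$ be the scale $(\omega,(d_{n(S,J)})_J)$.

**Lemma 4.4.** *The cone of $\mathbb Z$ with the metric $\ell_*(x-y)$ at the scale $\mathfrak s(S)$ is isometric to $\mathbb R\times\Sigma_S$ with the norm $\sqrt{|t|}+\|\theta\|$.*

*Proof.* Write $n=n(S,J)$. Then $M_j(S_n)=M_j(S)$ for $j\le J$. If $|x|\le Kd_n^2$, then (4.1) and the equality $d_{n+1}=d_n^4$ give
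$$\sum_{i<n}\ell_i(x)\le2d_n^{1/4},\qquad\sum_{i>n}\ell_i(x)\le4K.$$
Therefore, uniformly for such $x$, as $J\to\infty$,
$$\frac{\ell_*(x)}{d_n}=\sqrt{\frac{|x|}{d_n^2}}+\|\kappa(x/N_n)\|+o(1).\tag{4.2}$$
In particular, a sequence $(x_J)$ represents a point of the cone if and only if $x_J=O(d_n^2)$. Applying (4.2) to differences shows that
$$(x_J)\longmapsto\Big(\lim_\omega x_J/d_n^2,\ \lim_\omega\kappa(x_J/N_n)\Big)$$
is a well-defined isometric embedding.

To see that it is onto, fix $(t,\theta)$. Choose real numbers $\tau_J$ with $\tau_J/M_J\equiv\theta_J$ modulo $1$. Then $\tau_J/M_j\equiv\theta_j$ for all $j\le J$. Choose an integer $x_J$ with
$$|x_J-td_n^2|\le N_nM_J,\qquad x_J\equiv\lfloor N_n\tau_J\rfloor\pmod{N_nM_J}.$$
Since $n\ge 2^J$, we have $M_J\le2^{J^3}=o(d_n^{1/2})$, and so $x_J/d_n^2\to t$. Moreover $\|x_J/(N_nM_j)-\theta_j\|\le1/N_n$ for $j\le J$. Thus $(x_J)$ maps to $(t,\theta)$. ∎

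## 5. The group $G$ and its cones

### 5.1. The splitting

Let $H$, $C$, $k$, $G_0$ and $G$ be as in Theorem 1.3, and put
$$B=H\times\mathbb Z^{2k+3},\qquad B'=C\times\mathbb Z^{k+2}.$$
To present $G_0$, add to a finite presentation of $B$ generators $t_1,\dots,t_{k+2}$, which commute with each other and with a finite generating set of $C$. Thus $G_0$ and $G$ are finitely presented.

We distinguish the two copies of $G_0$ in $G$ by the subscripts $1$ and $2$. Then $G$ is the fundamental group of the segment of groups
$$B_1'\ \overset{C_1}{\text{———}}\ B_1\ \overset{1}{\text{———}}\ B_2\ \overset{C_2}{\text{———}}\ B_2'.$$
We generate $G$ by the generators of $H$ and the standard bases of the free abelian factors, in both copies.

The natural homomorphism $G\to H\times\mathbb Z^{2k+3}\times\mathbb Z^{k+2}$ takes generators to generators and is injective on each vertex group. Hence the metrics induced by $G$ on $B_i$ and $B_i'$ are the $\ell^1$ product metrics, with $C$ carrying $d_H$. Projecting further gives a $1$-Lipschitz homomorphism $\pi:G\to\mathbb Z^{3k+5}$ which kills the edge groups.

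Let $T$ be the Bass–Serre tree. We regard its vertices and edges as left cosets, so each edge is the intersection of its endpoints. An edge $e$ divides the vertices of $T$ into two *sides*. Let $G_e^+$ and $G_e^-$ be the unions of the cosets on the two sides.

The vertices containing a given element of $G$ span a subtree, so $G_e^+\cap G_e^-=e$. The endpoints of any edge of the Cayley graph lie in a common vertex of $T$. Therefore
$$\text{every edge path from }G_e^+\text{ to }G_e^-\text{ meets the coset }e.\tag{5.1}$$

### 5.2. Walls and chambers

Fix a scale $\mathfrak s$ at which $A=\mathrm{Con}_{\mathfrak s}(C,d_H)$ is connected and $k$-thin. Let $Y=\mathrm{Con}_{\mathfrak s}(G)$.

A *wall* is a set $W=\lim e_n$, where the $e_n$ are edges of $T$. It is empty, a point, or isometric to $A$, and so is closed and $k$-thin. The corresponding *half-spaces* $Y^\pm=\lim G_{e_n}^\pm$ are closed, and (5.1) gives
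$$Y^+\cup Y^-=Y,\qquad Y^+\cap Y^-=W.\tag{5.2}$$

A *chamber* is a non-empty set $P=\lim v_n$, where the $v_n$ are vertices of $T$. There are two types:

- If almost all $v_n$ are cosets of $B_1$ or $B_2$, then $P\cong\mathrm{Con}_{\mathfrak s}(H)\times\mathbb R^{2k+3}$, and $P$ has *type I*.
- Otherwise $P\cong A\times\mathbb R^{k+2}$, and $P$ has *type II*.

The map $Y\to\mathbb R^{3k+5}$ induced by $\pi$, again denoted $\pi$, is constant on every wall and non-constant on every chamber. In particular, no wall contains a chamber.

For $x,y\in Y$, write $x\not\sim y$ if there are disjoint open sets $U\ni x$ and $V\ni y$ such that $Y\setminus(U\cup V)$ is $k$-thin. Otherwise write $x\sim y$. This relation depends only on the topology of $Y$. By (5.2), if $x\in Y^+\setminus W$ and $y\in Y^-\setminus W$, then $x\not\sim y$.

**Lemma 5.1.** *We have $x\sim y$ if and only if some chamber contains both $x$ and $y$.*

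*Proof.* By Lemma 2.1, the complement of a closed $k$-thin set in a chamber is connected. This proves one direction.

Conversely, suppose $x\sim y$, and choose representatives $(x_n)$ and $(y_n)$. If $x_nC_1=y_nC_1$ for almost all $n$, we are done. Otherwise let $e_n^0,\dots,e_n^{m_n}$ be the edges of the geodesic in $T$ whose first and last edges are $x_nC_1$ and $y_nC_1$. For each of these edges, we may name the sides so that $x_n\in G_e^+$ and $y_n\in G_e^-$.

Let $i_n$ be the largest $i$ with $d(x_n,e_n^i)\le d(y_n,e_n^i)$. The inequality holds for $i=0$ and fails for $i=m_n$, so $0\le i_n<m_n$. Set
$$W=\lim e_n^{i_n},\qquad W'=\lim e_n^{i_n+1}.$$
Then $d(x,W)\le d(y,W)$. If $x\notin W$, neither point lies on $W$, and so $x\not\sim y$. Hence $x\in W$, and in the same way $y\in W'$. Both walls lie in the limit of the vertices shared by $e_n^{i_n}$ and $e_n^{i_n+1}$. ∎

**Lemma 5.2.** *Let $P=\lim v_n$ and $P'=\lim v_n'$ be chambers.*

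1. *If $e_n$ is an edge of the geodesic $[v_n,v_n']$, then $P\cap P'\subseteq\lim e_n$.*
2. *If $u_n$ is a vertex of $[v_n,v_n']$, then $P\cap P'\subseteq\lim u_n$.*
3. *If $P\ne P'$, then there are $p\in P$ and $p'\in P'$ with $p\not\sim p'$.*

*Proof.* In (1), the two chambers lie in opposite half-spaces, so (5.2) applies. Statement (2) is trivial if $u_n=v_n$ for almost all $n$. Otherwise it follows from (1), applied to an edge at $u_n$.

For (3), we have $v_n\ne v_n'$ for almost all $n$. Take a wall as in (1), and choose $p\in P$ and $p'\in P'$ off this wall. ∎

For $x\sim y$, put $N(x,y)=\{w\in Y:w\sim x\text{ and }w\sim y\}$.

**Lemma 5.3.** *The chambers are exactly the sets $N(x,y)$ whose points are pairwise related by $\sim$.*

*Proof.* Suppose $x,y,w$ are pairwise related. Lemma 5.1 gives three sequences of vertices, one for each pair. The median of the three $n$-th vertices lies on the geodesic between any two of them. By Lemma 5.2(2), the limit of the medians contains $x$, $y$ and $w$.

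Hence $N(x,y)$ is the union of the chambers containing both $x$ and $y$. If its points are pairwise related, then by Lemma 5.2(3) there is only one such chamber.

Conversely, given a chamber $P$, choose $x,y\in P$ with $\pi(x)\ne\pi(y)$. No wall contains both points. By Lemma 5.2(1), no other chamber does, so $P=N(x,y)$. Its points are pairwise related by Lemma 5.1. ∎

**Lemma 5.4.** *Let $P\cong A\times\mathbb R^{k+2}$ be a chamber of type II. The maximal non-empty sets of the form $P\cap P'$, where $P'\ne P$ is a chamber, are exactly the slices $A\times\{s\}$.*

*Proof.* Write $P=\lim g_nB_i'$, where $(g_n)$ represents a point of $P$. The edges at $g_nB_i'$ are the cosets $g_nC_it$ with $t\in\mathbb Z^{k+2}$. So the non-empty walls defined by such edges are exactly the slices.

By Lemma 5.2(1), each $P\cap P'$ is contained in a slice. Conversely, given a slice, let $P'$ be the limit of the other endpoints of the edges defining it. Then $P'$ contains the slice, and by Lemma 5.2(1) the intersection $P\cap P'$ equals the slice. Since the slices are pairwise disjoint, the statement follows. ∎

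### 5.3. Homotopy rigidity

In this subsection we assume that $C=\langle z\rangle$ and that $A$ is homeomorphic to $\mathbb R\times\Sigma_S$ with $S\neq\emptyset$. Let $K\le G$ be the first copy of $G_0$.

**Lemma 5.5.** *Let $(g_n)$ represent $x\in Y$, and let $Q=\lim g_nK$. Then $Q$ contains arbitrarily short loops through $x$ which are not null-homotopic in $Y$.*

*Proof.* Consider the wall $W=\lim g_nC_1$. As $A$ is homogeneous, we may identify $W$ with $\mathbb R\times\Sigma_S$ so that $x=(0,0)$. By Lemma 4.2(1), there are points $w\in W$ arbitrarily close to $x$ whose $\Sigma_S$-coordinate is not in the leaf of $0$.

Take the generator $t_1$ in $K$. Since it commutes with $C_1$, both of the chambers $\lim g_nB_1$ and $\lim g_nt_1B_1$ contain $W$. They are geodesic spaces, they are contained in $Q$, and they lie in opposite half-spaces of $W$. Join $x$ to $w$ by a geodesic in each of them. This gives a loop $\gamma$ in $Q$ of length $2d(x,w)$.

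Suppose $\gamma$ extends to a continuous map $f:\Delta\to Y$ of a disc. Apply Lemma 2.2 to the sets $f^{-1}(Y^\pm)$. We obtain a compact connected set $E\subseteq\Delta$ with $x,w\in f(E)\subseteq W$. Projecting to $\Sigma_S$ contradicts Lemma 4.2(2). ∎

**Lemma 5.6.** *The only continuous map $Y\to Y$ homotopic to the identity is the identity.*

*Proof.* For $g\in G$, define $\rho_g:G\to gK$ by $\rho_g(gu)=gu_1$. Here $u_1$ is the first syllable of $u$ in $G_0*G_0$ if that syllable lies in $K$, and $u_1=1$ otherwise. The map $\rho_g$ is a $1$-Lipschitz retraction. Every path from a point $y$ to a point with a different image passes through $\rho_g(y)$.

Suppose $f$ is homotopic to the identity and $f(x)=x'\ne x$. Choose representatives $(x_n)$ and $(x'_n)$, and fix a generator $b$ of the second free factor. Put $g_n=x_nb$ if $x_n^{-1}x_n'$ begins with a syllable in $K$, and $g_n=x_n$ otherwise. Then $(g_n)$ represents $x$, and $\rho_{g_n}(x_n')=g_n$.

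The maps $\rho_{g_n}$ therefore induce a continuous retraction $\rho:Y\to Q=\lim g_nK$, which takes the constant value $x$ on the open ball of radius $d(x,x')$ about $x'$.

Let $\gamma$ be a loop as in Lemma 5.5, so short that $f\circ\gamma$ lies in this ball. Then $\gamma=\rho\circ\gamma$ is freely homotopic to the constant loop $\rho\circ f\circ\gamma$, a contradiction. ∎

### 5.4. The Dehn function

**Lemma 5.7.** *Suppose that $C=\langle z\rangle$, that $|x|=O(|z^x|_H^2)$, and that $\delta_H(n)\preceq n^{4.5}$. Then $\delta_G(n)\preceq n^{10}$.*

*Proof.* The function $n^{10}$ is superadditive, so it suffices to treat $G_0$. We may include $z$ among the generators of $H$. Note that $\delta_B(n)\preceq n^{4.5}$.

Write a trivial word of length at most $n$ as $u_0\tau_1u_1\cdots\tau_mu_m$, where the $u_i$ are words in the generators of $B$ and the $\tau_i$ are words in the $t_j$. If $m\geq1$, the normal form theorem for amalgams leaves two possibilities.

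- Some $\tau_i$ is trivial in $\mathbb Z^{k+2}$. We delete it, using $O(n^2)$ relations.
- Some $u_i$ with $0<i<m$ represents an element $z^x$. Then $|x|=O(n^2)$. We rewrite $u_i$ as $z^x$, move it past $\tau_{i+1}$, and rewrite it as $u_i$ again. This uses $O((n^2)^{4.5}+n^3)=O(n^9)$ relations.

Each operation decreases $m$ and does not increase the length. After at most $n$ operations we are left with a trivial word of $B$ of length at most $n$. The total area is $O(n^{10})$. ∎

## 6. Proof of Theorem 1.3

Finite presentability was shown in Section 5.1. Let $h:\mathrm{Con}_{\mathfrak s}(G)\to\mathrm{Con}_{\mathfrak s'}(G)$ be a homeomorphism. It preserves the relation $\sim$. By Lemma 5.3, it therefore induces a bijection between the chambers of the two cones.

A chamber of type I contains a cube of dimension $2k+3$. A compact subset of a chamber of type II lies in the product of a compact set of dimension at most $k$ and a cube of dimension $k+2$, so it has dimension at most $2k+2$. Thus $h$ preserves types.

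By Lemma 5.4, $h$ carries each slice of a chamber of type II onto a slice of its image. These slices are copies of $\mathrm{Con}_{\mathfrak s}(C,d_H)$ and $\mathrm{Con}_{\mathfrak s'}(C,d_H)$, respectively. ∎

## 7. Proof of Theorem 1.1

By Lemmas 4.3 and 3.4, there are a finitely presented group $H$ with $\delta_H(n)\preceq n^{4.5}$ and an element $z\in H$ with $|z^x|_H\asymp\ell_*(x)$. Take $C=\langle z\rangle$ and $k=2$, so that
$$G_0=(H\times\mathbb Z^7)*_{\langle z\rangle}(\langle z\rangle\times\mathbb Z^4),\qquad G=G_0*G_0.$$
Since $\ell_*(x)\ge\sqrt{|x|}$, Lemma 5.7 gives $\delta_G(n)\preceq n^{10}$.

Fix a non-principal ultrafilter $\omega$. For each non-empty set $S$ of positive integers, let $Y_S=\mathrm{Con}_{\mathfrak s(S)}(G)$. By Lemma 4.4, the cone of $(C,d_H)$ at this scale is homeomorphic to $\mathbb R\times\Sigma_S$. This space is connected and $2$-thin by Lemma 4.1.

Suppose $f:Y_S\to Y_{S'}$ and $g:Y_{S'}\to Y_S$ are homotopy inverses. By Lemma 5.6, both compositions are identity maps, so $f$ is a homeomorphism. Theorem 1.3 then shows that $\mathbb R\times\Sigma_S$ and $\mathbb R\times\Sigma_{S'}$ are homeomorphic, and Lemma 4.1 gives $S=S'$. So the $2^{\aleph_0}$ cones $Y_S$ have distinct homotopy types.

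Finally, let $\omega_S$ be the image of $\omega$ under the injection $J\mapsto d_{n(S,J)}$. Then $Y_S$ is isometric to the cone of $G$ at the scale $(\omega_S,(n))$. ∎

*Proof of Corollary 1.2.* If the Continuum Hypothesis holds, the lower bound is Theorem 1.1 and the upper bound is from [KSTT]. If it fails, the lower bound is from [KSTT] and the upper bound is the number of ultrafilters on $\mathbb N$. ∎

## 8. Proof of Theorem 1.4

We use the definition of divergence from [DMS]. For vertices $a,b,c$ of a Cayley graph, let $r=d(c,\{a,b\})$, and consider the least length of a path from $a$ to $b$ avoiding the ball of radius $r/2-2$ about $c$. Then $\mathrm{Div}(n)$ is the supremum of this quantity over all triples with $d(a,b)\le n$. The lower bound below counts wall crossings, in the manner of [Ge], [Ma] and [BT].

By Lemma 3.4, choose a finitely presented group $H$ and a generator $z$ of $H$ with $|z^x|_H\asymp\ell(x)$. Let $L=H\times\langle u\rangle\times\langle v\rangle$, where $u$ and $v$ have infinite order, and set
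$$\Gamma=\langle L,t\mid tut^{-1}=uz\rangle .$$
This group is a finitely presented HNN extension. The exponent sums $h$ of $u$ and $h'$ of $v$ are $1$-Lipschitz homomorphisms $\Gamma\to\mathbb Z$.

**Lemma 8.1.** *We have $\mathrm{Div}_\Gamma(n)=O(n\,\ell(n))$.*

*Proof.* We may take $c=1$. If $r\ge2n$, a geodesic from $a$ to $b$ suffices. So assume $r<2n$. Then $|a|,|b|\le3n$, and every element with $|h|\ge n$ or $|h'|\ge n$ lies outside the ball of radius $r/2$. Put $M=10n$.

One of the two rays $\{au^{s}\}_{s\ge0}$ and $\{au^{-s}\}_{s\ge0}$ avoids the open ball of radius $r/2$. Indeed, if $au^s$ and $au^{-s'}$ both lie in it, then $s,s'>r/2$, whereas applying $h$ gives $s+s'<r$.

If the positive ray avoids the ball, follow it to $au^M$. Otherwise follow the negative ray to $au^{-M}$, and continue along the word $v^Mu^{2M}v^{-M}$, on which $|h|\ge 7n$ or $|h'|\ge 7n$. In either case we join $a$ to $au^M$ by an allowed path of length at most $5M$. The same applies to $b$.

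Now let $a=g_0,\dots,g_m=b$ be a geodesic, with $g_{i+1}=g_is_i$. The element $u^{-M}s_iu^M$ equals $s_i$ if $s_i\in L$, and equals $(z^Mt)^{\pm1}$ if $s_i=t^{\pm1}$. So $g_iu^M$ and $g_{i+1}u^M$ are joined by a path of length at most $1+|z^M|_H$ on which $h\ge M-4n-1\geq n$.

The total length is at most $10M+n(1+|z^M|_H)$. This is $O(n\,\ell(n))$, because $\ell(10n)\le10\ell(n)$. ∎

**Lemma 8.2.** *There is $c_0>0$ such that $\mathrm{Div}_\Gamma(2n)\ge c_0n\,\ell(n)$ for all large $n$.*

*Proof.* We first show that $d_L\le2d_\Gamma$ on each coset of $L$. A path between two points of a coset consists of edges in that coset and of excursions, each of which leaves and returns across a single edge of the Bass–Serre tree. The endpoints of an excursion differ by $u^s$ or $(uz)^s$. Applying $h$ shows that $|s|$ is at most the length of the excursion, and the claim follows.

Take $a=t^{-n}$, $b=t^n$ and $c=1$, so that $r=n$, and consider an allowed path from $a$ to $b$. For each $0\le i\le n/8$, its projection to the tree crosses the edge between $t^iL$ and $t^{i+1}L$. The last such crossing goes from $t^i(uz)^{s_i}$ to $t^{i+1}u^{s_i}$ for some integer $s_i$, and these last crossings occur in order of increasing $i$.

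Since the path avoids the ball,
$$n/2-2\le|t^{i+1}u^{s_i}|\le n/8+1+|s_i| .$$
Hence $|s_i|\ge n/4$ when $n\ge24$.

Between the crossings numbered $i-1$ and $i$, the path runs from $t^iu^{s_{i-1}}$ to $t^iu^{s_i}z^{s_i}$. By the first paragraph, this part has length at least $\frac12|z^{s_i}|_H$. Monotonicity and subadditivity give $\ell(s_i)\ge\ell(n)/4$. Summing over $1\le i\le n/8$ proves the lemma. ∎

Lemmas 8.1 and 8.2 show that $\mathrm{Div}_\Gamma(n)$ is equivalent to $n\,\ell(n)$. The functions $\log(1+|x|)$ and $|x|^{\alpha-1}$, for computable $\alpha\in(1,2]$, are effective gauges that are non-decreasing on $\mathbb N$. This completes the proof of Theorem 1.4. ∎

**Remark 8.3.** Two cases need no embedding theorem. Taking $H=\langle z,s\mid szs^{-1}=z^2\rangle$ gives divergence $n\log n$. Taking $z$ to generate the center of the integral Heisenberg group gives $n^{3/2}$.
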